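\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\defi}[1]{\emph{#1}}
\newcommand{\cd}{\mathcal D}
\newcommand{\co}{\mathcal O}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\labtequ}[2]{\begin{equation}\label{#1}\begin{minipage}[c]{0.88\textwidth}#2\end{minipage}\end{equation}}

\title{A coarse Kuratowski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the coarse Kuratowski conjecture of Georgakopoulos \& Papasoglu for finite and for locally finite graphs: if such a graph has neither $K_5$ nor $K_{3,3}$ as a $K$-fat minor, then it is quasi-isometric to a planar graph, with constants linear in $K$. No assumption is made on degree bounds, growth, symmetry or the cycle space.

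It follows that a complete Riemannian manifold is quasi-isometric to a planar graph if and only if it has neither Kuratowski graph as an asymptotic minor.
\end{abstract}

\section{Introduction}

Kuratowski's theorem explains every failure of planarity by one of two small graphs. Georgakopoulos \& Papasoglu \cite{GP} conjectured that the same two graphs explain every failure of planarity at large scales. Call a graph \defi{quasi-planar} if it is quasi-isometric to a planar graph. A \defi{$K$-fat} minor is a minor whose branch sets and branch paths are at distance at least $K$ from each other unless they are incident, and an \defi{asymptotic} minor is a graph that is a $K$-fat minor for every $K$. A quasi-planar graph has neither $K_5$ nor $K_{3,3}$ as an asymptotic minor \cite{GP}. The \defi{coarse Kuratowski conjecture} asserts the converse.

The analogous statement for a single excluded graph holds for $K_3$ and stars \cite{GP}, for $K_{2,3}$ and $K_4^-$ \cite{CDNRV,FP}, for $K_4$ \cite{AJKW} and for $K_{2,t}$ \cite{ADG1}. It fails in general \cite{DHIM}, and already for $K_6$, $K_{4,4}$ and $K_{2,2,2}$ \cite{ADG2}. Towards the planar case, MacManus \cite{Mac} settled Cayley graphs of finitely presented groups, and Davies \cite{Dav} and Chang, Conroy, Tan \& Zheng \cite{CCTZ} proved that string graphs are quasi-planar. Georgakopoulos \& Molinari \cite{GM} characterised quasi-planar graphs by iterated intersection graphs, and list the conjecture among the main open problems about this class. Albrechtsen \cite{Alb} asks about the special case where the cycle space is generated by short cycles.

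We prove the conjecture.

\begin{theorem}\label{main}
There is a constant $M$ with the following property. Let $G$ be a connected graph, finite or locally finite, that has neither $K_5$ nor $K_{3,3}$ as a $K$-fat minor. Then there is a planar graph $H$ on $V(G)$ such that
\[ \frac{d_G(u,v)}{MK}\le d_H(u,v)\le M\,d_G(u,v)\qquad\text{for all }u,v\in V(G).\]
\end{theorem}

Subdivisions of $K_5$ show that the dependence on $K$ cannot be better than linear. We make no attempt to estimate $M$.

\subsection{Consequences}

Theorem~\ref{main} adds an excluded-minor condition to the characterisation of \cite[Theorem~1.7]{GM}.

\begin{corollary}
The following are equivalent for a connected, locally finite graph $G$:
\begin{enumerate}[label=(\roman*)]
\item $G$ is quasi-planar;
\item $G$ has neither $K_5$ nor $K_{3,3}$ as an asymptotic minor;
\item $G$ is an iterated subdivision-cover-intersection-graph of a planar graph, in the sense of \cite{GM}.
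\end{enumerate}
\end{corollary}

A proper geodesic space is quasi-isometric to a locally finite graph, and asymptotic minors are invariant under quasi-isometry \cite{GP}. Hence (i) and (ii) are equivalent for all such spaces, in particular for complete Riemannian manifolds.

A sufficiently fat $K_5$ or $K_{3,3}$ contains any given subdivision of that graph as an induced minor. So we also obtain the following, which answers \cite[Question~7.2]{GM} when both Kuratowski graphs are excluded.

\begin{corollary}
Fix a subdivision of $K_5$ and a subdivision of $K_{3,3}$. The connected finite graphs that contain neither as an induced minor are uniformly quasi-planar. Hence, by \cite{GM}, they arise from planar graphs by a bounded number of subdivision-cover-intersection operations.
\end{corollary}

\subsection{Outline of the proof}

We draw $G$ in the plane so that only nearby parts cross, and then apply Davies' theorem. As in the planarity test of Auslander \& Parter \cite{AP}, we grow a subgraph $X$ by adding paths, put each bridge of a new path on one of its two sides, and recurse into the resulting discs.

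In the coarse setting each step makes a bounded error in the cyclic order around the boundary of a disc, and unboundedly many steps can take place near one point. To keep these errors from adding up, we do not hand the cyclic order down the recursion. We only maintain that $X$ is coarsely 2-connected and that its vertices have simple routes to a root. In Section~\ref{sec:states} we show that this determines the cyclic order up to an absolute error, so that it can be recomputed at each step. The tools for this are developed in Sections~\ref{sec:circle} and~\ref{sec:sides}. Sections~\ref{sec:cut} and~\ref{sec:draw} carry out one step of the recursion.

To keep $X$ 2-connected we add nearly geodesic ears. Such ears need not exist, for example in a hyperbolic funnel. In Section~\ref{sec:slits} we show that the region can then be cut by two \defi{slits}, which run from $X$ to its free boundary. Section~\ref{sec:proof} completes the proof.

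\section{Preliminaries}

\subsection{Notation and known results}

We write $d$ for the distance in $G$ and $B(Y,x)$ for the set of vertices within distance $x$ of $Y$. Two sets are \defi{$x$-apart} if their distance exceeds $x$. A \defi{leg} from $v$ to $Y$ is a shortest $v$--$Y$ path, and its end in $Y$ is its \defi{foot}. We identify vertex sets, such as $\{\varphi\ge x\}$ for a function $\varphi$, with the subgraphs they induce.

A \defi{$K$-fat model} of a multigraph consists of a connected branch set for each vertex and a branch path for each edge, joining the branch sets of its ends, such that any two non-incident ones are at distance at least $K$. A fat model of a graph yields one of each of its minors, and a $K$-fat minor of a contraction of $G$ is a $K$-fat minor of $G$.

A \defi{$\Delta$-drawing} of $G$ assigns to each vertex a connected finite union of polygonal arcs in the plane, its \defi{region}, so that adjacent vertices have intersecting regions and vertices with intersecting regions are at distance at most $\Delta$. The intersection graph of the regions is a string graph between $G$ and $G^\Delta$.

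A graph is \defi{$(x,y)$-inseparable} if, for every set $Y$ of diameter at most $x$, all vertices outside $B(Y,y)$ lie in one component of $G-Y$. The \defi{outer-torso} of a bag of a tree-decomposition is obtained by contracting each component of its complement. We use the following results.

\begin{theorem}\label{known}
\begin{enumerate}[label=(\roman*)]
\item \cite{Dav,CCTZ} Finite string graphs are uniformly quasi-planar.
\item \cite{DHIM} If $G$ has no $K$-fat $H$ minor, then $G^K$ has no $3$-fat $H$ minor.
\item \cite{AG} For each $x$, every connected graph has a tree-decomposition whose outer-torsos are $(x,7x+4)$-inseparable and whose adhesion sets have intrinsic diameter bounded in terms of $x$. Each induced bag embeds in $G$, and is quasi-isometric to its outer-torso, with additive distortion bounded in terms of $x$.
\item \cite[Theorem~4.3 and Corollary~5.5]{GM} If $G$ has a tree-decomposition with adhesion sets of bounded diameter, whose induced bags are connected and uniformly quasi-planar with respect to $d_G$, then $G$ is quasi-planar. Every quasi-planar graph is bi-Lipschitz equivalent to a planar graph. In both statements the resulting constants depend only on the given ones.
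\end{enumerate}
\end{theorem}

From now on, until Section~\ref{sec:final}, $G$ is a finite connected graph with no $K$-fat $K_5$ or $K_{3,3}$. We put $N=10^{12}$ and fix constants
\[K\ll\kappa\ll\mu\ll\sigma\ll a_0\ll h_0\ll R\ll\rho\ll L\ll\eta\ll D\ll r\ll s\ll\Delta_0\ll\Delta ,\]
each sufficiently large in terms of the preceding ones. Further constants will be inserted between these. The ratios $L/\rho$ and $\eta/\rho$ are absolute constants. We write $O(x)$ for a quantity bounded in terms of $x$ and smaller constants.

\subsection{Configurations}\label{sec:conf}

The hypothesis on $G$ enters only through Lemma~\ref{planar} below.

\begin{definition}
Let $x\ge K$, let $n$ be an absolute constant, and let $y=1000nx$. A \defi{configuration} at scale $x$ is a finite family of connected subgraphs, called \defi{cores}, and of geodesics with ends in cores, called \defi{tracks}, such that
\begin{enumerate}[label=(C\arabic*)]
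\item every ball of radius $100y$ meets at most $n$ cores and contains at most $n$ ends of tracks;
\item a vertex of a track at distance more than $y$ from both its ends is $y/10$-apart from all cores and all other tracks.
\end{enumerate}
\end{definition}

\begin{lemma}\label{planar}
The cores of a configuration can be enlarged to connected sets, called \defi{blobs}, which together with the remaining parts of the tracks form an $x$-fat model of a planar multigraph. Each blob lies within $O(x)$ of its cores. Two cores lie in one blob only if they are joined by a sequence of cores in which consecutive ones are within $O(x)$.
\end{lemma}

\begin{proof}
The \defi{stubs} of a track are its two end segments of length $2y$, or the whole track if it is shorter than $10y$. Start with the cores and stubs as blobs, and as long as two blobs are within distance $x$, join them by a shortest path. (For boundedly many sets this merging appears in \cite{DHIM}.)

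By induction, each added path is within $2nx$ of a core or stub of its blob. Indeed, each path added within $2nx$ of it has merged two blobs that have a core or stub within $10nx$ of it. By (C1) there are fewer than $2n$ such paths, so by following them we reach a core or stub.

By (C2), no added path comes within $x$ of the remaining part of a track. So we have an $x$-fat model, and its multigraph is planar by Wagner's theorem.
\end{proof}

A path, cycle or tree $Y$ is \defi{$(x,e)$-straight} if it is a union of an absolutely bounded number of geodesics, and any two of its vertices within distance $x$ in $G$ are within distance $e$ in $Y$. We make it a configuration by taking as cores its parts near the ends of these geodesics.

\begin{lemma}\label{straight}
Suppose each of at most $N$ vertices is joined to a common vertex by at most $N$ consecutive geodesics. Then for every $x$ these vertices lie in an $(x,O(x))$-straight tree within $O(x)$ of the geodesics, all of whose leaves are among them.
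\end{lemma}

\begin{proof}
For two vertices, put $y=x$ and regard the geodesics as the pieces of a walk. As long as two non-consecutive pieces are within $10y$, join them, discard everything in between, and replace $y$ by $10y$. This happens fewer than $2N$ times. Then, for each two consecutive pieces in turn, join the first vertex of the former that is within $y$ of the latter to the last vertex of the latter within $y$ of it. The resulting walk contains a path as required.

To add a further vertex, take a tree and a path from that vertex to it, both straight for $3x$. Stop the path when it first comes within $x$ of the tree, and add a leg.
\end{proof}

We use two standard ways of producing tracks.

\emph{Links.} Suppose two sets $C,C'$ are joined by a path, and $x\ll z\ll d(C,C')$. Take as a core the subpath from the last vertex at distance $z$ from $C$ to the next vertex at distance $z$ from $C'$, and as tracks the legs from its ends to $C$ and $C'$. This \defi{link} approaches $C\cup C'$ at only two points. Thus we can add a bounded number of links between the components of a configuration, each at a smaller scale than the previous one. A track on which a link lands is subdivided.

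\emph{Attaching by legs.} Let $Y$ be $(10t,e)$-straight, where $x\ll t\le e$. Suppose some cores at distance at least $t$ from $Y$ are given legs to $Y$ of length $t$, with at most $N$ starting in any ball of radius $t$. Group the starting vertices into clusters, merging two clusters whenever their distance is less than $100$ times the largest of their diameters and $100y$. The clusters have diameter $O(x)$. In each cluster keep one leg, and join the other starting vertices to its start. A segment of the kept leg just beyond the cluster serves as a track, and the rest of the leg as a core. So in the planar graph each given core has, for each of its legs, an edge to a blob on $Y$ near the foot of that leg. In all applications the feet are spread out enough that this blob occupies a part of $Y$ of length at most an absolute multiple of $e$.

\section{Finite sets on a circle}\label{sec:circle}

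A \defi{circle} is either a metric circle with its length metric $\delta$, or a finite cyclically ordered set whose points are labelled by vertices of $G$. In the second case, $\delta(p,q)$ is the smaller of the diameters in $G$ of the label sets of the two closed $p$--$q$ arcs.

A \defi{gap} of a finite set $I$ is a closed arc between consecutive points of $I$. A set $J$ \defi{$t$-fits} $I$ if it lies within $\delta$-distance $t$ of one gap of $I$. Two sets \defi{$t$-conflict} if one of them does not $t$-fit the other. On a metric circle, fitting is symmetric. On any circle,
\labtequ{arcs}{if $I$ and $J$ lie within $t$ of two complementary closed arcs, respectively, then they do not $3t$-conflict.}

Given a family of finite sets, its \defi{$t$-groups} are defined recursively: each member is a $t$-group, and so is the union of two $t$-conflicting $t$-groups. Two sets $I,J$ \defi{clash} if one of the following holds:
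\begin{enumerate}[label=(\alph*)]
\item two points of $I$ interlace with two points of $J$, and each of the former is more than $t/100$ from each of the latter;
\item there are three pairs, each consisting of a point of $I$ and a point of $J$ within $t/15$ of each other, and different pairs are more than $t/5$ apart.
\end{enumerate}

\begin{lemma}\label{clash}
If two $t$-groups $t$-conflict, then a member of one clashes with a member of the other.
\end{lemma}

\begin{proof}
Put $c=t/100$. Say that a pair $p,q$ \defi{splits} a set if the set is not within $c$ of either $p$--$q$ arc. If a pair splits a group, then it splits a member. For otherwise a minimal split subgroup is the union of two conflicting groups lying within $c$ of opposite arcs, contrary to \eqref{arcs}.

Let the groups be $I$ and $J$. If a pair from $J$ splits $I$, then it splits a member of $I$. A pair from this member then splits $J$, and hence a member of $J$, which gives (a).

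So suppose no pair from either group splits the other. If some point of $J$ were more than $c$ from $I$, then $J$ would be within $c$ of the gap of $I$ containing it, contrary to \eqref{arcs}. So each group is within $c$ of the other. Then $I$ has no four points pairwise more than $2c$ apart, and so $I\cup J$ is within $3c$ of at most three points. By \eqref{arcs}, there are exactly three and they are more than $t/3-3c$ apart. Also by \eqref{arcs}, two subsets of $I\cup J$ can conflict only if each has a point near all three. So each group has a member with this property, which gives (b).
\end{proof}

The \defi{depth} of a point in an interval containing it is its distance from the nearer end. The next lemma is a variant of an interval lemma of Nguyen, Scott \& Seymour \cite{NSS}.

\begin{lemma}\label{cover}
Suppose each point of $[\alpha,\beta]$ has depth at least $\ell/2$ in some member of a finite family of intervals. Then the family contains intervals $[a_1,b_1],\dots,[a_m,b_m]$ such that $\alpha$ has depth at least $\ell/16$ in the first and in no other, the same holds for $\beta$ and the last, and
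\[a_{i+1}-a_i,\quad b_{i+1}-b_i,\quad b_i-a_{i+1},\quad a_{i+3}-b_i\ \ge\ \ell/8 .\]
\end{lemma}

\begin{proof}
Move to the right from $\alpha$, following each interval $[a,b]$ by one containing $b-\ell/4$ at depth at least $\ell/2$. This gives a subfamily that covers $[\alpha,\beta]$ at depth $\ell/4$ and whose right ends are at least $\ell/4$ apart. Within it, move to the left from $\beta$, following $[a,b]$ by an interval containing $a+\ell/16$ at depth at least $\ell/4$. Now the left ends are at least $3\ell/16$ apart, and we cover at depth $\ell/16$. Take a minimal subfamily that does so. Then $b_i-a_{i+1}\ge\ell/8$ and $a_{i+3}\ge b_{i+1}-\ell/8\ge b_i+\ell/8$.
\end{proof}

For the rest of this section the circle is metric, $\ell=10^5u$ and $w=10u$. A family is \defi{sparse} if each arc of length $u$ meets at most ten of its members. Paths and cycles \defi{of $t$-conflicts} are taken in the graph whose edges are the $t$-conflicting pairs.

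\begin{lemma}\label{thin}
Let $\Lambda$ be an arc whose complement is longer than $2\ell$. Let $I_0,\dots,I_m$ be a path of $\ell$-conflicts, no three members of which pairwise $u$-conflict. Suppose its inner members lie within $\ell/3$ of $\Lambda$ and its ends do not. Suppose each member not lying within $\ell/4$ of $\Lambda$ is labelled good or bad, with $I_0$ good and $I_m$ bad. Then some of the $I_i$ form a sparse path of $w$-conflicts from a good set to a bad set.
\end{lemma}

\begin{proof}
View the $\ell/2$-neighbourhood of $\Lambda$ as an interval. The \defi{span} of a subset of it is its convex hull. An inner member $J$ \defi{absorbs} a member $I$ if some point of $I$ has depth at least $\ell/16$ in the span of $J$, but $I$ and $J$ do not $w$-conflict. In that case $I$ is within $w$ of the span of $J$.

Consider a sequence $J_0,J_1,\dots$ in which each set absorbs the previous one. At each step an end of the span moves inwards by at most $w$. We claim that no end moves inwards by $5w$ over any range of steps. Otherwise take a minimal such range. It contains three indices between any two of which this end moves inwards by at least $2w$, while neither end moves inwards by more than $6w$ within the range. If $i<j$ are two of these indices, then $J_i$ has a point at distance at least $2w$ from the span of $J_j$, and a point of depth at least $\ell/16-6w$ in it. So the three sets pairwise $u$-conflict, a contradiction.

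Hence all members that can be reached from $I_0$ or $I_m$ by such sequences are labelled. Choose two of them, $I$ and $I'$, with different labels and with no other such member between them on the path. If they are adjacent we are done. Otherwise consider the members between them. Consecutive spans overlap in length at least $\ell$, and $I$ and $I'$ have points $\alpha$ and $\beta$ of depth at least $\ell$ in the first and last span. Apply Lemma~\ref{cover} to the interval between $\alpha$ and $\beta$. Consecutive members of the resulting chain $w$-conflict. Its ends $w$-conflict with $I$ and $I'$, as they do not absorb them. An arc of length $u$ meets at most three members of the chain.
\end{proof}

\begin{proposition}\label{colour}
Suppose a finite family of finite sets has no sparse odd cycle of $u$-conflicts. Then it can be $2$-coloured so that $\ell$-conflicting sets have different colours.

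Suppose moreover that $\Lambda$ is as in Lemma~\ref{thin}, and that colours are prescribed for the sets not lying within $\ell/4$ of $\Lambda$, so that a sparse path of $u$-conflicts between two such sets has even length exactly when their prescribed colours agree. Then the colouring can be chosen as prescribed on all sets not lying within $\ell/3$ of $\Lambda$.
\end{proposition}

\begin{proof}
We show that
\labtequ{parity}{if $I_0,\dots,I_m$ is a path of $\ell$-conflicts and $I_0,I_m$ $w$-conflict, then $m$ is odd.}
Take a shortest counterexample. Then every other $w$-conflict among the $I_i$ is between indices of different parity. Put $J=I_0\cup I_m$. If an inner member $u$-conflicts with neither $I_0$ nor $I_m$, then by \eqref{arcs} both lie within $u$ of the same gap of it, so it fits $J$. Hence each inner member $I_i$ that $w$-conflicts with $J$ $u$-conflicts with one of $I_0,I_m$, and with only one as there is no triangle. Call it good if this is $I_0$ and $i$ is odd, or this is $I_m$ and $i$ is even. Otherwise call it bad. So $I_1$ is good and $I_{m-1}$ is bad.

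Choose a good and a bad member that $\ell/3$-conflict with $J$, with no such member between them. If at most one member lies between them, they are joined by a path of $w$-conflicts with at most three members. Otherwise, by \eqref{arcs}, the members between them lie within $\ell/3$ of one gap $\Lambda$ of $J$ and of no other gap, and Lemma~\ref{thin} applies. In either case, adding one or both of $I_0,I_m$ to the resulting path gives an odd cycle of $u$-conflicts. Each arc of length $u$ meets at most seven of its members. This contradiction proves \eqref{parity}, and with it the first assertion.

For the second, consider a component of the graph of $\ell$-conflicts, and call a set good if its colour is the prescribed one. Suppose the component has both a good and a bad set not lying within $\ell/3$ of $\Lambda$. Lemma~\ref{thin} gives a sparse path of $w$-conflicts from a good set to a bad one. By \eqref{parity} the colours alternate along it, contrary to the hypothesis. So it suffices to exchange the colours in some components.
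\end{proof}

\section{The two sides of a straight cycle}\label{sec:sides}

Let $\kappa\ll t\le e$. In this section $Y$ is either a $(10t,e)$-straight cycle, or the union of a $(10t,e)$-straight path $P$ and a connected set $Z$ containing its ends, such that only the first and last $e$ vertices of $P$ are within $10t$ of $Z$. In the second case we view $Y$ as a metric circle by collapsing $Z$ to a point $\infty$, and we treat $Z$ as a core.

The \defi{bridges} are the components of $\{d(\cdot,Y)\ge t\}$. A \defi{tail} is a leg to $Y$, and its \defi{position} is its foot. Two tails \defi{touch} if they come within $\kappa$. We will later use the following definition for other tails and positions as well.

\begin{definition}
An \defi{obstruction} of separation $\ell$ consists of two connected sets $C,C'$, each in a bridge, with tails as in one of the following cases.
\begin{enumerate}
\item[(X)] Each set has two tails. The set $C$ with its tails is $\kappa$-apart from $C'$ with its tails. The positions of $C$ interlace with those of $C'$ and are more than $\ell$ from them.
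\item[(Y)] The sets are $10\kappa$-apart. Each has three tails, which initially move away from $C\cup C'$ at unit speed and do not return. The tails form three pairs, each with one tail of either set, and tails in different pairs do not touch. If we keep only one position from each pair whose tails touch, then the three pairs lie on three arcs that are more than $\ell$ apart.
\end{enumerate}
\end{definition}

Neither pattern can be drawn in a disc with the positions on the boundary. In case (Y) this would give a drawing of $K_{3,3}$.

\begin{lemma}\label{sides}
There is an absolute constant $c$ such that the bridges can be $2$-coloured with no monochromatic obstruction of separation $ce$.
\end{lemma}

\begin{proof}
Let $u$ be a large absolute multiple of $e$, and let $ce=10^5u$. The \defi{classes} are the components of $\{d(\cdot,Y)\ge t/4\}$. We first show that
\labtequ{F1}{no obstruction of separation $u/100$ has both its sets in one class.}
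In case (X), take as cores the two sets with their tails down to distance $t/5$ from $Y$. In case (Y), take $C$ and $C'$ as cores, the first $\kappa$ edges of each tail as a track, and the rest of each tail down to distance $t/5$ as a core. Where two tails touch above this level, join them and keep only one below the junction. If the two sets are not yet connected, add a link along a path in the class. Attach everything to $Y$ by the remaining parts of the tails. In the planar graph of Lemma~\ref{planar}, the whole obstruction lies on one side of the cycle $Y$, which is impossible.

Identify each bridge with the set of positions of its vertices at distance exactly $t$ from $Y$. Within each class, merge bridges into $u$-groups until no two groups $u$-conflict. At each merge, Lemma~\ref{clash} gives two clashing bridges. By \eqref{F1} they are within $10\kappa$, and we join them by a shortest path. So each group becomes a connected set at distance at least $t-10\kappa$ from $Y$, and $u$-conflicting groups lie in different classes. Next,
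\labtequ{F2}{the groups in any sparse path or cycle of $u$-conflicts can be assigned sides of $Y$ so that consecutive groups have different sides.}
Take the groups as cores. Witness each conflict by a clash, and attach the groups to $Y$ by the corresponding legs. If distinct bridges come within $t/10$ of a common vertex, then they have positions within $e$ of each other. So sparseness gives (C1). Groups in different classes are $t$-apart, and so they lie in different blobs. Each blob lies on one side of the cycle $Y$, and two blobs that clash lie on different sides.

By \eqref{F2} there is no sparse odd cycle of $u$-conflicts. Colour the groups by Proposition~\ref{colour}. By \eqref{F1}, the two sets of an obstruction of separation $10^5u$ lie in different classes. Their groups then $10^5u$-conflict, and so they have different colours.
\end{proof}

\section{States and their cyclic orders}\label{sec:states}

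Fix a vertex $o$. Let $X$ be a connected subgraph of $G$, and call $\varphi=d(\cdot,X)$ the \defi{height}. Let $S$ be a non-empty union of components of $\{\varphi\ge r\}$, all contained in one component $A^*$ of $\{\varphi\ge r/3\}$. Let $A$ be the component of $\{\varphi\ge\eta\}$ containing $A^*$.

A vertex is \defi{exposed} if it is joined to $A$ by a path in $\{\varphi>\sigma\}$ of length at most $4\eta$. Let $U$ be the set of vertices that are not exposed. A radius $a$ is \defi{small} if $a_0\le a\le\eta/10^7$, \defi{large} if $100\eta\le a\le D/10^7$, and \defi{admissible} in either case.

\begin{definition}
The pair $(X,S)$ is a \defi{state} if
\begin{enumerate}[label=(S\arabic*)]
\item each vertex of $X$ is joined to $o$ by at most $20$ consecutive geodesics lying in $U$;
\item for each admissible $a$ and each vertex $c$, the vertices of $X$ outside $B(c,10^5a)$ lie in one component of $U-B(c,a)$.
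\end{enumerate}
\end{definition}

Fix a state. Unless we say otherwise, legs go to $X$, and a \defi{foot} is the foot of a leg from a vertex of $A$. It is \defi{deep} if this vertex can be chosen in $A^*$. A \defi{descent} is a path from a vertex $v\in A$ to a foot, of length at most $\varphi(v)+R$. Its \defi{port} is its first vertex of height $h_0$.

Let $\cd_0$ be the set of vertices joined to $A$ by a path in $\{\varphi\ge h_0\}$ of length at most $3\eta$. Define $\cd$ in the same way with $2h_0$ in place of $h_0$. Note that $d(\cd_0,U)\ge h_0-\sigma$.

\subsection{Frames}

A \defi{frame} for a family of descents is a $\mu$-fat model of a graph consisting of a cycle, the \defi{rim}, and one further vertex joined to it by \defi{spokes}. The rim may degenerate to an edge or a vertex. We require that
\begin{itemize}
\item the branch set of the further vertex is the \defi{hub} $H=B(\cd_0,z)$, for some $z\le h_0/10$;
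\item each spoke begins with $100\mu$ edges of a leg from a vertex of minimum height in $H$, and each port is joined in $H$ to the start of a spoke, \defi{its} spoke, by a path of length at most $h_0/2$;
\item the rest of the model lies in $\{\varphi\le h_0\}\cup B(U,h_0/10)$;
\item ports whose spokes end in the same branch set are within $R/2$ of each other.
\end{itemize}
Suppose the descents are legs whose feet are $10h$-apart, where $10h_0\le h\le100\eta$. Then we can \defi{raise} the frame to height $h$. That is, we prolong the spokes up the legs to height $h$, and replace the hub by a connected subset of $\cd_0\cap\{\varphi\ge h\}$ containing their new starts. For $h>\eta$ we do this only with legs from $A^*$.

\begin{lemma}\label{frame}
Any family of at most $N$ descents has a frame.
\end{lemma}

\begin{proof}
Let $\mu\ll\nu\ll a_0$. Choose $z$ with $\nu\ll z\ll h_0$ such that any two ports are within $z$ or $100z$-apart, and put $H=B(\cd_0,z)$. From one port in each cluster take a leg, and call its vertex of height $h_0-z$ a \defi{leaf}. By (S1) and Lemma~\ref{straight} there is a $(10\nu,O(\nu))$-straight tree $T$ with these leaves. It follows the legs near the leaves, and lies within $O(\nu)$ of the legs and $U$. If all ports are within $R/2$, then $T$ gives a frame with a one-vertex rim. Otherwise each leaf is joined in $T$, by a path of length $O(h_0)$, to a vertex within $O(\nu)$ of $U$ and of height at most $\sigma+O(\nu)$.

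A \defi{chord} is a path in $B(U,h_0/20)$ at distance at least $\nu$ from $T$, together with legs of length $\nu$ from its ends to $T$. Apply (S2) with $a=a_0$, and project onto $T$ those parts of the resulting path that are near $T$. This shows that
\labtequ{detour}{for $c\in T$, any two leaves at distance at least $R/10$ from $c$ are joined by chords and subpaths of $T$ that avoid the ball of radius $a_0/2$ around $c$ in $T$.}

\emph{Choosing chords.} For each branch vertex $c$ of $T$, choose a bounded number of chords witnessing \eqref{detour}. Now consider a maximal path of $T$ without inner branch vertices, viewed as an interval running from left to right. Call a chord \defi{long} if it starts on the left of the point $a_0/8$ after the left end of the interval, possibly outside the interval, and ends on the right of this point. Choose a long chord reaching furthest to the right. Let $\alpha$ be the rightmost of the following points, where they exist: its right end, the point $a_0/5$ after the left end of the interval, and the last point that is within $R/10$ of all leaves on the left. Choose a chord and define $\beta$ symmetrically.

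If $\alpha<\beta$, then by \eqref{detour} the points between them are covered at depth $a_0/2$ by chords. By the choice of $\alpha$ and $\beta$, both ends of these chords lie well inside the interval. Choose a chain of them by Lemma~\ref{cover}. If $\alpha\ge\beta$, one further chord suffices to cover at depth $a_0/100$ any remaining point that has a leaf at distance at least $R/9$ on both sides. Only boundedly many chords have been chosen outside the chains, and none of them ends strictly between a pair $\alpha,\beta$.

\emph{Replacing chains by lanes.} In each chain, join consecutive chords whose paths are within $\kappa$, and keep only the two outer legs of each resulting union. We obtain $J_1,\dots,J_m$, with feet $a_i<b_i$ satisfying the inequalities of Lemma~\ref{cover}. If $m\le4$, keep them as chords. Otherwise form two \defi{lanes}, one for each parity, by joining $J_i$ to $J_{i+2}$ along the part of $T$ between $b_i$ and $a_{i+2}$. Delete the rest of $T$ between $\max(\alpha,a_2)$ and $\min(\beta,b_{m-1})$. By those inequalities, the parts of $T$ in the two lanes are far from each other and from what remains of $T$. Each lane joins the two sides of the deleted interval.

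Take a leaf-to-leaf path $P$ of $T$ containing a given chain, and apply Lemma~\ref{sides} to $P\cup H$ with $\mu\ll t\ll\nu$. Consecutive members of any chain on $P$ form an obstruction (X), so the two lanes of that chain have opposite colours. Every other lane or chord also has a single colour. Lanes or chords that come within $O(\mu)$ of each other away from $T$ have the same colour.

Now apply Lemma~\ref{planar} at scale $\mu$ to $H$, the remainder of $T$, and the boundedly many lanes and chords, attached to this remainder by their outer legs. By the previous paragraph, no blob contains both lanes of a chain. So deleting $H$ and a blob formed by lanes and chords leaves all leaves connected. Every other blob has diameter $O(\nu)$. By the choice of the chords, deleting it and $H$ leaves all leaves in one component, apart from a set of leaves of diameter at most $R/4$.

In the planar graph minus $H$, direct each cutvertex towards this component. Some block has all its cutvertices directed towards it. The vertex $H$ lies in a face of this block, and all leaves attach to the block on the boundary of that face. Take this boundary as the rim, and absorb into its branch sets the paths leading to the spokes.
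\end{proof}

\begin{lemma}\label{diagonal}
Consider a frame, possibly raised, with hub $H$. Let $x_1,\dots,x_4$ be the starts of spokes that end in four distinct branch sets, in this cyclic order. Let $Z$ be an $x_1$--$x_3$ path in $H$, and suppose $x_2,x_4$ are joined to $Z$ by paths $J_2,J_4$ in $H$ that are $10\mu$-apart from $x_1$ and $x_3$. Then there are no paths $P_1,P_2$ at distance at least $\mu$ such that
\begin{itemize}
\item $P_1$ joins $x_1$ to $x_3$, and comes closer than $\mu$ to $H$ only along the beginnings of their spokes;
\item $P_2$ joins $x_2$ to $x_4$, and has distance at least $\mu$ from $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\kappa\ll t\ll\mu$. By (S1) and Lemma~\ref{straight} there is a $(10t,O(t))$-straight $x_1$--$x_3$ path $P$ that begins and ends along the two spokes and is otherwise far from $H$. Colour the bridges of $P\cup Z$ by Lemma~\ref{sides}.

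We map paths of $G$ to the plane as follows. Draw $P$ as a horizontal segment, and map vertices within $t$ of $P$ to their feet. Map each maximal subpath in a bridge to a semicircle, above or below the segment according to its colour, or to a vertical ray if it ends at $\infty$. Since there is no monochromatic obstruction (X), paths at distance at least $\mu/2$ have disjoint images.

Stop $J_2$ and $J_4$ when they first come within $t$ of $Z$, so that their images end in rays. Suppose both rays point upwards. Join them far above the segment. Join this junction and the two ends of the segment to a large circle around the picture. With the image of the frame we obtain a $K_{3,3}$ minor in the plane: one side consists of the first and third branch sets and the junction, and the other of the second and fourth branch sets and the circle.

So the rays point in opposite directions. Then the image of $J_2\cup P_2\cup J_4$ separates the two ends of the segment, and so it meets the image of $P_1$, a contradiction.
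\end{proof}

\subsection{The cyclic order}

\begin{lemma}\label{near}
Let $a\ge100R$ be admissible. Consider four descents with feet $y_1,\dots,y_4$, where $d(y_2,y_4)\le a/20$ and $y_1,y_3$ are $10^6a$-apart from $y_2$. If $a$ is large, suppose also that the first and third descents are joined by a path in $A$ avoiding $B(y_2,a)$. Then in no frame do their spokes end in four distinct branch sets in the order $1,2,3,4$.
\end{lemma}

\begin{proof}
If $a$ is small, then $A$ avoids $B(y_2,a)$. So in both cases we can take $Z$ in Lemma~\ref{diagonal} to avoid this ball, running up the first descent, through $A$ and down the third. Let $J_2,J_4$ run up their descents and on through $A$. Let $P_2$ be a geodesic. Let $P_1$ consist of the legs from $x_1$ and $x_3$ and a path in $U-B(y_2,a)$ given by (S2). This contradicts Lemma~\ref{diagonal}.
\end{proof}

\begin{proposition}\label{order}
There is a cyclic order $\co$ on the feet with the following properties.
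\begin{enumerate}[label=(O\arabic*)]
\item If at most $N$ legs have feet that are $\rho$-apart, then every frame has them in the order $\co$, up to reversal.
\item Let $a\ge1000R$ be admissible. Let $y,y'$ be feet within $a/100$, and let $z,z'$ be feet $10^7a$-apart from $y$. If $a$ is large, suppose that legs at $z$ and $z'$ are joined by a path in $A$ avoiding $B(y,2a)$; this holds if they are deep. Then $z,z'$ do not separate $y,y'$ in $\co$.
\item Consider a configuration, at scale at most $\mu$ and with boundedly many components, that lies in $\cd$ except for at most $N$ descents, which are cut off at their ports. Then its planar graph can be drawn in a disc with the descents ending on the boundary, in the order $\co$ up to permutations within clusters of feet of diameter $O(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Two frames for four legs with $R$-apart feet have the same cyclic order up to reversal. For otherwise raise both to height $10h_0$; the second then contains paths that contradict Lemma~\ref{diagonal} for the first.

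Choose a maximal set of feet that are pairwise $R$-apart, the \defi{net}, and a leg for each. We have just defined which pairs separate each other in any four net points. Any five have a common frame, so this relation satisfies the axioms of a separation relation, which involve at most five points. Hence it comes from a cyclic order of the net. Insert each remaining foot next to a nearest net point to obtain $\co$.

By Lemma~\ref{near}, in a frame containing both, a leg and the leg of its net point are not separated by two legs far from them. This gives (O1). It also shows that if the descents are partitioned into clusters whose mutual distances are large compared with their diameters and with $R$, then the clusters occupy disjoint arcs of the rim, in the order $\co$. Such a partition with diameters $O(R)$ always exists.

If (O2) fails, then the net points of $z,z'$ separate those of $y,y'$. In a frame for these and for the legs at $z,z'$, the legs at $z,z'$ also separate the net points of $y,y'$. This contradicts Lemma~\ref{near}.

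For (O3), make the configuration connected by links along paths in $\cd$. Add the rim and spokes of a frame, and join each port to its spoke. In the planar graph of Lemma~\ref{planar}, the configuration lies on one side of the rim.
\end{proof}

We regard $\co$ as a circle, with the metric $\delta$ of Section~\ref{sec:circle}. By (O2), feet at distance at most $x$, where $R\le x\ll\eta$, are at $\delta$-distance at most an absolute multiple of $x$.

Two cyclic orders on a set of labelled points are \defi{equivalent} if, possibly after reversing one, they can be joined by curves across an annulus, one for each point, so that only curves with labels within $O(s)$ cross.

\begin{lemma}\label{equiv}
Suppose that, for some $x$, points with labels within $x$ are at $\delta$-distance at most $s$ in both orders, and that any four points with $x$-apart labels have the same order in both up to reversal. Then the two orders are equivalent.
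\end{lemma}

\begin{proof}
Choose a maximal set of points with $x$-apart labels. It has the same order in both, up to reversal. In each order, move every other point along its short arc to a fixed chosen point within $x$ of it. Then permute the points gathered at each chosen point.
\end{proof}

\section{Enlarging $X$}\label{sec:cut}

We will enlarge $X$ to a graph $X'$ in one of three ways. Primes refer to $X'$.

\emph{Erosion.} We add a geodesic with both ends in $X$ that has no subpath of length $10\eta$ in $A$.

\emph{An ear.} We add a path consisting of two legs from $A$ joined by a geodesic in $A$. Its feet $p,q$ are $\eta$-apart.

\emph{A pair of slits.} We add two paths that are $D$-apart, each consisting of a geodesic in $A$ followed by a leg. Their first vertices are their \defi{tops}, and their feet are $p,q$. Each slit has two \defi{markers}, which are not added to $X$. A marker is a path that starts on the slit, runs in $A$ and ends with a leg. It comes within $10\rho$ of the slits only within $20\rho$ of its own top, and after its first $\sigma$ edges it is $\sigma$-apart from them. The feet of the slits and markers are $s$-apart. Each $p$--$q$ arc of $\co$ contains first the foot of a marker of the slit at $p$, and then that of a marker of the slit at $q$. The \defi{distant part} of this arc consists of the feet between these two, or within $20\eta$ of one of them. We require that
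\labtequ{sep}{no connected subset of $\cd$ that is $\sigma$-apart from the slits contains vertices of $A$ of height $\eta$ with feet in both distant parts.}

Ears and pairs of slits are called \defi{cuts}. We also require that two vertices of a cut at distance $x\le\eta/10$ are at distance at most $10x$ along it.

A \defi{successor} is a pair $(X',S')$ where $S'\subseteq S$ is a non-empty union of components of $\{\varphi'\ge r\}$ lying in one component of $\{\varphi'\ge r/3\}$. Note that $U\subseteq U'$. In this section and the next we assume that all successors are states.

For slits we have
\labtequ{markU}{for each successor, the two markers ending on one of the arcs lie in $U'$.}
Indeed, suppose a vertex of a marker is exposed for the successor. If its old height is at least $5\eta$, then the path exposing it lies in $A$, and we can continue along the marker. Otherwise $A'$ has a vertex whose old leg ends within $20\eta$ of the foot of the marker. In both cases $A'$ extends to a set as in \eqref{sep} that reaches the corresponding distant part. This cannot happen for both arcs.

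\subsection{Positions}

Draw $\co$ on the boundary of a disc. For an erosion put $Y=X$. For a cut put $Y=X'$, and draw the cut as an arc from $p$ to $q$, which divides the disc into two discs. For slits, the middle of this arc corresponds to no vertex.

Let $A^+$ consist of $A$, all legs from $A$ to $X$, and all legs from these vertices to $Y$. The \defi{bridges} are now the components of $B(A^+,10\kappa)\cap\{d(\cdot,Y)\ge\rho\}$.

Fix forests of legs to $X$ and to $X'$. For a cut, the \defi{tail} of $v\in A^+$ is its leg to $X'$. For an erosion, the tail follows the leg to $X'$ as long as $\varphi>7\eta$, and then the leg to $X$. In that case vertices of $A$ with $\varphi'\le\eta$ have $\varphi\le7\eta$, so the tail stays in $A$ until it switches. A tail from $\{\varphi'\ge r/3\}$ then ends within $14\eta$ of the new foot.

We will assign each bridge one of the discs, its \defi{colour}; for an erosion there is only one. The \defi{position} of a vertex is the end of its tail, except that feet within $\delta$-distance $L$ of $p$ or $q$ are moved to that point. The boundary of each disc is a labelled circle.

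\begin{proposition}\label{cut}
The bridges can be coloured so that
\begin{enumerate}[label=(\roman*)]
\item the positions of each bridge lie on the boundary of its disc;
\item there is no monochromatic obstruction of separation $10L$;
\item for each successor, ordering the vertices of $A'^*$ by their positions is equivalent to ordering them by their feet in $\co'$, where each vertex is labelled by its new foot.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Erosion.} Here (i) is trivial. For (ii), form a configuration as in the proof of \eqref{F1} and apply (O3).

For (iii) we use Lemma~\ref{equiv} with $x=10^4\eta$. Its first hypothesis follows from (O2) with a large radius, for both states. For the old state, the path required in (O2) runs up two tails and through $A'^*$. For the second hypothesis, suppose four vertices with $x$-apart new feet have different orders. Take an old frame for the final legs of their tails, and raise a new frame for their new legs to height $100\eta$. Two disjoint arcs of the old rim, continued up the tails, contradict Lemma~\ref{diagonal} for the new frame.

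\emph{Cuts.} We follow the proof of Lemma~\ref{sides}, with $t=\rho$ and $u=L/10^5$, and with (O3) in place of Lemma~\ref{planar}. The \defi{classes} are the components of $B(A^+,\rho/10)\cap\{d(\cdot,Y)\ge\rho/4\}$; they lie in $\cd$. Consider a tail that ends on the cut. If it ends at height at most $R$, then, continued backwards to $A$ and forwards along the cut, it is a descent. Otherwise it stays in $\cd$.

Consider a configuration consisting of the cut and of sets in classes, attached to $Y$ by legs. For slits, add the markers, each stopped at distance $\rho$ from its slit and attached by a leg. However, when all the sets lie in one class, omit the markers that come within $\rho/100$ of that class. Draw the configuration by (O3). We claim that
\labtequ{oneside}{the legs of each connected part lying in a class all end on the boundary of one of the two discs, up to an error of $\delta$-distance at most $u/1000$.}
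For an ear this is clear. For slits, a slit and one of its markers bound a \defi{pocket}. A part whose blobs avoid that marker either lies in the pocket, in which case the claim holds, or has no leg ending in the pocket, except near the top or near the foot of the marker. If the part lies in no such pocket, then its legs end near the tops, in distant parts, or in pockets of markers that its class approaches. By \eqref{sep}, all these distant parts and markers belong to the same arc. This proves \eqref{oneside}. Two parts that belong to the same disc in this sense cannot form an obstruction in it.

Fold the two boundaries onto one metric circle. It contains the cut as an arc $\Lambda$, where the middle part between two slits has length $10L$. Beyond each end of $\Lambda$ it has an arc of length $10L$, and these two arcs meet in a point $\infty$. A foot at $\delta$-distance $x<10L$ from $p$ or $q$ goes to the point at distance $x$ beyond that end, and all other feet go to $\infty$. This map is monotone on the boundary of each disc.

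Now \eqref{F1} follows from \eqref{oneside}, both for the folded circle and for the boundary of a disc containing all the positions involved. So we can form groups on the folded circle as before. By \eqref{oneside}, the feet of a group that are more than $L/4$ from $p$ and $q$ all lie on one arc, and we prescribe the corresponding colour.

Statement \eqref{F2} also follows from \eqref{oneside}, with prescribed sides respected if we add one suitable leg at each end of a path. We only need to check the bounds. In a sparse family at most $10^8$ groups have a foot on $X$, so there are at most $N$ descents. If distinct bridges come within $\rho/100$ of a common vertex, then each has a tail of length at most $2\eta$ starting near it. These tails end on $X$ or on boundedly many stretches of the cut of length at most $10\eta$. As $\eta/u$ is an absolute constant, sparseness gives (C1).

Colour the groups by Proposition~\ref{colour}. Then (i) holds. Consider a monochromatic obstruction of separation $10L$. By \eqref{F1} its sets lie in different classes. If one of their groups lies within $L/3$ of $\Lambda$, then the two groups $L$-conflict on the folded circle, which is impossible. Otherwise link each set, within its group, to a leg whose foot is more than $L/3$ from $p$ and $q$. By \eqref{oneside} both sets are then drawn in the disc of their colour, again a contradiction. This proves (ii).

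For (iii) we use Lemma~\ref{equiv} with $x=10^4L$. The first hypothesis follows from (O2) with a small radius and from the straightness of the cut. For the second, take four vertices of $A'^*$ with $x$-apart new feet. Draw the configuration consisting of the cut, $A'^*$ and their four tails, at scale $\mu$. Consider the subgraph formed by the old rim, the cut and, for slits, the markers of one arc. By the proof of \eqref{markU} we can choose these markers to lie in $U'$ and not to be omitted. After contracting the parts of the rim that belong to one cluster, this subgraph is a cycle with ears, and so it is 2-connected. Hence $A'^*$ lies in a face bounded by a cycle. By \eqref{oneside}, the four tails end on this cycle in the order of their positions, up to reversal. The cycle lies in $\{\varphi'\le L\}\cup B(U',h_0)$. If $\co'$ gave a different order, then two disjoint arcs of this cycle would contradict Lemma~\ref{diagonal} for a new frame raised to height $100L$.
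\end{proof}

\section{Drawing a state}\label{sec:draw}

A \defi{hop} is a pair of vertices at distance at most $10\kappa$, together with a geodesic between them. A \defi{request} is a hop with a \defi{label} $w\in V(G)$ such that $d(w,v)+\varphi(v)\le3r$ for both its ends $v$. This condition is preserved when $X$ grows, and when $v$ moves down a leg.

Given a state and a finite family of requests with ends in $A^*$, we place \defi{terminals} on the boundary of a disc, in the order $\co$. There is one for each end $v$ of a request, and one for each edge from $S$ to a vertex $v\notin S$. It is placed at the foot of $v$ in a fixed forest of legs.

The state is \defi{drawable} if for every such family we can draw in the disc a region for each vertex of $B(S,1)$ and a curve for each request, so that
\begin{itemize}
\item each region and curve contains its terminals;
\item the ends of each edge meeting $S$ have intersecting regions;
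\item objects that intersect have labels within $\Delta$, a region being labelled by its vertex.
\end{itemize}

\begin{lemma}\label{step}
If all successors are drawable, then so is $(X,S)$.
\end{lemma}

\begin{proof}
Every crossing that we create is between objects with labels within $O(s)\ll\Delta$; we call such objects \defi{close}. The drawings of successors are inserted unchanged into disjoint discs. So no errors accumulate.

The \defi{pieces} are the components of $\{\varphi'\ge r\}$ in $S$. Each vertex of $B(S,1)$ outside the pieces has its region based at its position. It remains to draw the pieces and the following curves: one for each edge of $G$ that meets $S$ but no piece; one from each neighbour of $S$ along its old leg to its old terminals; and one for each given request, along its hop and the old legs of its ends. Split these curves into hops between vertices of $A^+$. Each hop is to be drawn between the positions of its ends, and with the label of its curve it is a request for $X'$.

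If a hop has an end within $2\rho$ of $Y$, draw it along $\co$ and the cut. By (O2) and straightness it passes only close positions. Every other hop lies in one bridge, and so belongs to one disc.

Fix a disc. A \defi{society} is a set of its pieces and a finite family of requests in its bridges, with terminals ordered by position. We show that every society can be drawn, by induction on the number of pieces and then on the number of requests. By Proposition~\ref{cut}(ii), two hops with interlaced positions are within $O(r)$ of each other. So if there is no piece, we draw the requests as straight segments.

\emph{Splitting at a neck.} A \defi{neck} is a hop $f$ between vertices of $A^+$, in a bridge of our colour, with an end of new height at most $r/2$. Its two positions divide the circle into two sides. Call a terminal \defi{tied} to $f$ if its tail comes within $\kappa$ of $f$ or the tails of $f$, or if its position is within $10L$ of a position of $f$. Since there is no obstruction (X), the untied terminals of a piece all lie on one side. Assign the piece to such a side. Assign each request to every side containing one of its ends. Call this \defi{productive} if both sides get a piece, or if one side gets no piece and contains both ends of some request.

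Suppose it is productive. We draw the two resulting societies in two smaller discs, each with the original cyclic order. The terminals of one society that lie on the other side are all close to $f$, so they may be permuted freely. For a request assigned to both sides, connect its two copies through these terminals.

It remains to connect each terminal $b$ of a piece that lies on the wrong side. If its position is within $10L$ of a position of $f$, we go along the circle. Otherwise a vertex on the tail of $b$ forms a hop with an end of $f$ or with a vertex on a tail of $f$. We add this hop, with the label of $b$, as a request to the society of the other side. It leads from a position of $f$ to the position of $b$, as required. New requests go only to a society with fewer pieces, so the induction applies.

So we may assume that no neck is productive. Then on one side of each neck all terminals are within $O(r)$ of it. Let $\delta^*$ be the metric of the circle formed by the terminals alone. It follows that
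\labtequ{ties}{two terminals are at $\delta^*$-distance $O(r)$ if their positions are within $10L$, or if their tails are joined by a neck.}

\emph{Splitting at a gap.} Identify each piece with its set of terminals, and merge the pieces into $s$-groups for $\delta^*$ until no two groups conflict. Suppose there are at least two groups, or that some request $s$-fits the only group. Then there is a gap of one group such that another group, or that request, lies within $s$ of the gap. Every other group lies within $s$ of this gap or of its complement.

Move the terminals of the groups, and of that request, past close terminals into their arcs. Draw all requests as straight segments, and cut the disc along the segment between the ends of the gap. The boundary order of each part differs from the original order of its society only by exchanges of close terminals. Indeed, two requests change their order only if they interlace. So the induction applies to both parts.

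\emph{The remaining case.} Now there is a single group, and every request conflicts with it. By Lemma~\ref{clash}, each merge of two groups involves two clashing pieces. We claim that these are within $10\kappa+2$, or have tails that touch above height $r/2$.

Suppose not. By \eqref{ties}, terminals that are far apart in $\delta^*$ have positions more than $100L$ apart and tails that do not touch. So a clash of type (a) is an obstruction (X). Consider a clash of type (b). If in some pair the tails do not touch and the positions are more than $10L$ apart, then this pair and one suitable terminal from each other pair give an obstruction (X). Otherwise the three pairs give an obstruction (Y). Each case contradicts Proposition~\ref{cut}(ii).

Hence all pieces lie in one component of $\{\varphi'\ge r/3\}$. Each request clashes with a piece, and so by the same argument it lies in this component too. Thus the pieces form a successor, and the requests are admissible for it. We draw it, and pass to the required boundary order by Proposition~\ref{cut}(iii).
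\end{proof}

\section{Finding slits}\label{sec:slits}

Fix a state and a forest of legs, so that each vertex of $A$ has one foot. In this section we prove the following.

\begin{proposition}\label{slits}
Suppose that the feet of the vertices of $A^*$ have diameter more than $\Delta_0$, and that for any two adjacent vertices of $A$, with feet $y,y'$,
\begin{enumerate}[label=(N\arabic*)]
\item $d(y,y')\le s$;
\item $y,y'$ are not separated in $\co$ by two deep feet that are $10s$-apart from both.
\end{enumerate}
Then there is a pair of slits.
\end{proposition}

Let $D\ll W\ll r$. By (N1) there is a path in $A^*$ among whose feet are $100W$ \defi{stations} that are pairwise $100s$-apart. They divide $\co$ into arcs, which we number cyclically. For $v\in A$, let $\theta(v)$ be the number of the arc containing its foot. For $v\in\cd\setminus A$, fix a path from $v$ to $A$ as in the definition of $\cd$, and use its first vertex in $A$.

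By (N2) and (O2), $\theta$ changes by at most $1$ along an edge of $\cd$, and by at most $x+1$ between vertices of $\cd$ at distance $x\le\eta$. When it changes along an edge of $A$, both feet are within $11s$ of the station passed.

A \defi{crossing} of $[i,j]$ is a path in $\cd$ from $\theta=i$ to $\theta=j$ whose inner vertices have values strictly in between. Our path in $A^*$ visits all stations. So, after renumbering, it contains a crossing $Z^*$ of $[-20W,50W]$. We find one slit in the window $[-10W,10W]$, and the other in the same way in $[20W,40W]$.

Let $\Omega$ be the union of the legs from the ends of those edges of $A$ along which $\theta$ changes between $0$ and $1$. Let $\Omega_t$ be its part of height at most $t$, and put
\[g=d(\cdot,X\cup\Omega_t).\]
Choose $t$ maximal such that some crossing $Z$ of $[-10W,10W]$ has $g\ge D$ throughout. Such a $t$ exists: $Z^*$ contains such a crossing for $t=0$, and every crossing in $A$ meets $\Omega$.

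The \defi{drop} of $v\in A$ follows its leg as long as $g>2D$. Then it follows a fixed forest of shortest paths to $X\cup\Omega_t$ until it reaches $\Omega_t$ or height $\eta$, and finally it follows the leg from there. The drop of $v\in\cd\setminus A$ first takes the fixed path to $A$. Along a drop, $\theta$ changes by at most $2D$. Once $g\le2D$, it decreases at unit speed until it is at most $4\eta$, and then it stays at most $4\eta$.

\subsection{Two consequences of planarity}

\labtequ{span}{Any two crossings of an interval of length $W/4$, both with $g\ge D$, are joined by a part of a drop from one of them followed by at most $\kappa$ edges.}
To see this, choose two vertices on each crossing, with well separated and alternating values of $\theta$, and add their drops. By (O3) the two resulting sets come within $\kappa$, and the drops do not.

Let $C,C'$ be connected sets in $\cd$ that are $100\kappa$-apart and contain the parts in $\cd$ of the legs from the first and the last vertex of $Z$, respectively. A \defi{connector} is a connected set in $\cd$ at distance exactly $10\kappa$ from both.
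\labtequ{two}{There are no two connectors that are $100\kappa$-apart, each having a vertex with $|\theta|\le7W$ whose drop is $100\kappa$-apart from $C$, from $C'$ and from the other connector.}
Indeed, legs from the connectors to $C$ and $C'$ are tracks, and each drop contains a track where it leaves its connector for the last time. Apply (O3). The two connectors give two arcs between the feet of $C$ and $C'$. One of them separates the other connector from the part of the boundary on which both drops end. This is a contradiction, whether or not the two drops meet.

\subsection{A separating drop}

Let $n=130$ and $\kappa\ll\gamma_n\ll\dots\ll\gamma_0\ll\lambda\ll\sigma$.

\begin{lemma}\label{drop}
There is a vertex $m$ with $|g(m)-D|\le100\lambda$ and $|\theta(m)|\le5W$ whose drop comes within $\sigma$ of every crossing of $[-8W,8W]$.
\end{lemma}

\begin{proof}
Suppose not. We construct a crossing of $[-10W,10W]$ with $g\ge D+1$, contradicting the choice of $t$.

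A \defi{move} goes from a vertex to one within distance $\lambda$, or between two vertices with $g\ge D$ of which one lies on the drop of the other. Write $C^{(j)}$ for the set of vertices reachable from $C$ in at most $j$ moves. Let $I_k$ consist of the first $k$ vertices of $Z$, and let $J_k$ be the part of $Z$ after its last vertex in $I_k^{(60)}$.

We let $k$ run from the first index $k_0$ with $\theta=-3W$ to the first index $k_1$ with $\theta=3W$. Then $\theta\le3W$ on $I_k$. By \eqref{span} we have $\theta>-4W$ on $J_k$, and $\theta>2W$ on $J_{k_1}$.

\emph{Step 1: a high path from $I_k^{(3)}$ to $J_{k+1}^{(3)}$.} The sets $I_k$ and $J_{k+1}$ are joined by at most $62$ moves. This gives a path $Z_0$ between the two end legs of $Z$. Its vertices with $g<D+\gamma_0$ and $|\theta|\le7W$ lie in $I_k\cup J_{k+1}$ or within $y_0=100\lambda$ of one of at most $n$ \defi{centres}. Each centre satisfies the two inequalities in the lemma. We remove the centres one at a time. We construct paths $Z_j$ and radii $y_j=O(\lambda)$ such that
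\labtequ{raise}{every $v\in Z_j$ with $|\theta(v)|\le7W-10jD$ and $g(v)<D+\gamma_j$ either is within $y_j$ of one of $n-j$ centres, or satisfies $g(v)\ge D-100j\kappa$ and $d(v,I_k\cup J_{k+1})\le2(\gamma_1+\dots+\gamma_j)$.}

Let $m$ be a remaining centre. If $Z_j$ avoids $B(m,10y_j)$, keep $Z_j$. Otherwise let $C$ be its part up to its first vertex in this ball and $C'$ its part from its last such vertex on, each with its end leg. If they come within $100\kappa$, join them by a geodesic.

Suppose they do not. Then $B(m,10y_j-10\kappa)$ is a connector. By \eqref{raise} we have $g\ge D-2y_j$ on $Z_j$ for the relevant values of $\theta$, so the drop of $m$ is $100\kappa$-apart from $C\cup C'$. By assumption, some crossing of $[-8W,8W]$ is $\sigma$-apart from this drop. Add the drops of its two ends. Their feet interlace with the feet of $C$ and of the drop of $m$. So by (O3) the extended crossing comes within $\kappa$ of $C$, and likewise of $C'$. Hence it contains a path that is a second connector. Join $C$ to $C'$ through it to obtain $Z_{j+1}$.

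Let $v$ be a vertex of this connector to which \eqref{raise} applies for $j+1$. Its drop is far from the ball around $m$, because $v$ is $\sigma$-apart from $m$ and $g$ decreases at unit speed. By \eqref{two}, its drop comes within $100\kappa$ of some $v'\in C\cup C'$. Then
\[g(v')\le g(v)+100\kappa<D+\gamma_j\quad\text{and}\quad d(v,v')\le g(v)-g(v')+200\kappa .\]
So \eqref{raise} for $v'$, which is not near $m$, implies \eqref{raise} for $v$. All other new vertices are within $100\kappa$ of $C\cup C'$, and the same applies to them.

Let $\Pi_k$ be the subpath of $Z_n$ from its last vertex in $I_k^{(3)}$ to its next vertex in $J_{k+1}^{(3)}$. By \eqref{raise}, $g\ge D+\gamma_n$ at its inner vertices with $|\theta|\le6W$. By \eqref{span} it crosses neither $[-6W,-5W]$, which $I_k$ crosses, nor $[5W,6W]$, which $J_{k+1}$ crosses. So $|\theta|\le6W$ and $g\ge D+\gamma_n-1$ on all of $\Pi_k$.

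\emph{Step 2: joining these paths.} Let $C$ and $C'$ be $I_k^{(10)}$ and $J_k^{(10)}$, each with its end leg. Both $\Pi_{k-1}$ and $\Pi_k$ contain a connector for them. Each connector has a vertex exactly $30$ moves from $I_k$, and so at least $30$ moves from $J_k$. The part of its drop with $g\ge D-11\lambda$ is within $13$ moves of it, so the drop is $100\kappa$-apart from $C\cup C'$. By \eqref{two}, one connector or its drop comes within $100\kappa$ of the other connector. Hence $\Pi_{k-1}$ and $\Pi_k$ are joined by a path with $g\ge D+\gamma_n/2$.

Each of these joins is between two of the original paths $\Pi_k$, so the losses do not add up. We obtain a connected set with $g\ge D+\gamma_n/2$ that contains a crossing of $[-W,W]$. On $Z^*$ we have $g>2D$ wherever $|\theta|\ge W/2$. So by \eqref{span} we can extend this set along $Z^*$ to a crossing of $[-10W,10W]$ with $g\ge D+1$.
\end{proof}

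\begin{proof}[Proof of Proposition~\ref{slits}]
Take as a slit the drop given by Lemma~\ref{drop}. It comes near $Z^*$, so it reaches height $r/4$. Hence it consists of a shortest path to $\Omega_t$ followed by a leg in $\Omega$, and its foot is near a station. Its markers are the two parts of $Z$ from an end to the first vertex at distance $\sigma$ from the slit, each extended by a leg to the slit and by its leg to $X$. Since $g\ge D$ on $Z$, they approach the slit only near its top. Their feet are near other stations.

Do the same in the second window. A set violating \eqref{sep} would contain a crossing of $[-8W,8W]$ or of $[22W,38W]$, contrary to Lemma~\ref{drop}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\begin{proposition}\label{drawing}
Suppose $G$ is $(2\Delta_0,15\Delta_0)$-inseparable. Suppose also that $G$ has an isometric cycle of length at least $\Delta$, or that its cycle space is generated by cycles of length at most $K$. Then $G$ has a $\Delta$-drawing.
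\end{proposition}

\subsection{The initial states}

We start from a connected \defi{base} $X_0$ that satisfies (S1), and satisfies (S2) with $10a$ in place of $10^5a$.

In the first case let $X_0$ be the isometric cycle, with $o$ on it. Lemma~\ref{sides} with $t=\rho$ assigns its bridges to the two discs it bounds, with no monochromatic obstruction. By Lemmas~\ref{diagonal} and~\ref{equiv}, the order along the cycle is equivalent to $\co$ for each state $(X_0,S)$. So the proof of Lemma~\ref{step} gives a $\Delta$-drawing of $G$, provided all these states are drawable.

In the second case pick any $o$, and let $C$ be a component of $G-B(o,100\Delta_0)$. Its neighbourhood cannot be split into two non-empty parts that are $K$-apart. Otherwise some cycle through $C$ and the ball would use an odd number of the edges from $C$ to the first part, while every cycle of length at most $K$ uses an even number; this is an argument of Tim\'ar \cite{Tim}. Let $X_0$ consist of this neighbourhood and of geodesics between its vertices at distance at most $K$. Then $X_0$ is connected and $B(o,100\Delta_0)\subseteq U$, which gives (S1). If $B(c,a)$ meets $X_0$, then the vertices of $X_0$ outside $B(c,10a)$ reach $o$ avoiding it, which gives (S2). All vertices outside the sets $S$ are within $100\Delta_0+2r$ of $o$, and may be drawn with arbitrary crossings. So again it suffices that the states $(X_0,S)$ with $S\subseteq C$ are drawable.

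\subsection{The recursion}

Put $\lev=d(\cdot,X_0)$, and fix a forest of shortest paths to $X_0$, called \defi{verticals}. Some vertices of $X$ will be called \defi{main}; initially all are.

Suppose the feet of the vertices of $A^*$ have diameter at most $\Delta_0$. Then the neighbourhood of $S$ has diameter at most $2\Delta_0$. Some vertex outside $S$ is far from it, namely $o$ or a vertex of the cycle. By inseparability, $S$ lies within $15\Delta_0$ of its neighbourhood. So all labels are within $\Delta$ of each other, and the state is drawable.

Otherwise we apply the first of the following rules that is possible, and continue with each successor.
\begin{enumerate}[label=(R\arabic*)]
\item Suppose the vertical $\Gamma$ of some main vertex is not contained in $X$. We keep the same $\Gamma$ until it has been added. If it has a subpath of length $10\eta$ in $A$, add a maximal such subpath, with the legs from its ends, as an ear. Otherwise add $\Gamma$ by erosion, and make its vertices main.
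\item Suppose (N1) fails. Follow the two legs up from their feet until they first come within $D$, and join them there by a geodesic. Add this ear.
\item Suppose (N2) fails, with separating feet $z,z'$. Do the same, ignoring approaches below height $2D$.
\item Otherwise add the slits of Proposition~\ref{slits}.
\end{enumerate}
The vertices added by (R2)--(R4) are main.

We check that (R3) gives an ear. Let $P$ be a path from $z$ to $z'$ along two legs and through $A^*$. If the two given legs came within $D$ at a height between $2D$ and $r/4$, then joining them would give a path that crosses $P$, contrary to (O3). If they came within $\eta$ below height $2D$, then either the same argument applies, or their feet are within $5\eta$, contrary to (O2). So we do get an ear $Q$, and by (O3) it comes within $\kappa$ of the part of $P$ in $A^*$.

Take the two parts of $P$ from an end to the first vertex at distance $\sigma$ from $Q$, extended by legs to $Q$, and call them markers too. For each successor, one of them lies in $U'$. Otherwise, as in the proof of \eqref{markU}, a connected subset of $A$ that is $\sigma$-apart from $Q$ would have feet within $20\eta$ of both $z$ and $z'$. By (O2) these interlace with the feet of $Q$, contrary to (O3).

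\begin{lemma}\label{invariant}
All pairs produced by these rules are states.
\end{lemma}

\begin{proof}
Consider the ears added for one vertical $\Gamma$. A leg of one of them can land on an earlier one only within $2\eta$ of an end of its subpath of $\Gamma$, or on a leg there. These subpaths are disjoint and have length at least $10\eta$, so this cannot happen twice in succession. Hence each end of such a subpath is joined in $X$ to the graph as it was before we started on $\Gamma$, by at most five geodesics of total length at most $6\eta$. Once $\Gamma$ has been added, every vertex that is not main lies on a leg of length $\eta$ from a main vertex. Before (R2)--(R4), all main vertices have their verticals in $X$. Together these facts give (S1).

For (S2), fix $a$ and $c$, and put $B=B(c,a)$. Call $v$ \defi{remote} if
\[d(v,c)+10\max\{0,\lev(v)-\lev(c)\}\ge10^4a .\]
A remote vertex is at distance at least $900a$ from $c$. We show by induction that
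\labtequ{remote}{the remote vertices of $X$, and the vertices of $X_0$ outside $B(c,10a)$, lie in one component of $U-B$.}
For large $a$ we claim this only for main vertices. This suffices for (S2). Indeed, a vertex outside $B(c,10^5a)$ on an ear of the current $\Gamma$ can move along it, away from $c$, to an end, and from there it reaches a remote main vertex within $10\eta$.

Since $U$ only grows, we need only connect each new remote vertex $v$ to that component. If $B$ misses the old graph $X$, which is connected, it suffices to reach any vertex of it.

\emph{Verticals.} Let $v\in\Gamma$. If $\lev(v)\ge\lev(c)$, then moving up $\Gamma$ keeps us remote, and we reach its top, which is an old main vertex. Otherwise move down. This avoids $B$ and ends at a vertex of $X_0$ at distance at least $d(v,c)/2$ from $c$.

\emph{Ears for small $a$, and ears of \textup{(R2)}.} By straightness, one of the two parts of the ear from $v$ to a foot avoids $B$. So we may assume that $B$ meets the old $X$. Then $B$ meets the ear only within $2a$ of a foot. The feet are at least $10^7a$ apart, so $v$ reaches a foot that is far from $c$, and from there a remote vertex covered by \eqref{remote}.

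\emph{Ears of \textup{(R3)} for large $a$.} If $c$ has height more than $10D$, or is $s$-apart from both feet, argue as before. Otherwise the markers avoid $B$ and end far from $c$. If $B$ meets the leg of $v$ above $v$, then $B$ misses the old $X$ and we move down. If not, we move up and follow the marker that lies in $U'$.

\emph{Slits.} Suppose the part of the slit below $v$ avoids $B$. Then we are done, unless $B$ meets the old $X$ and $c$ is within $10^5a$ of the foot. In that case, and also when $B$ meets the slit below $v$, we have $g(c)<D-a$, and $B$ avoids the slit above $v$ and the first $\sigma$ edges of the markers. So $B$ avoids $Z$. It also avoids the legs of the markers, whose values of $\theta$ and whose feet are far from those of the slit. We move up and follow the marker given by \eqref{markU}. Either its foot is far from $c$, or $B$ misses the old $X$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{drawing}]
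Each rule enlarges $X$, so the recursion terminates. By Lemmas~\ref{invariant} and~\ref{step}, all states that occur are drawable. In particular the initial ones are.
\end{proof}

\subsection{Conclusion}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{known}(ii) it suffices to treat $K=3$. Write $\Delta_0(K)$ and $\Delta(K)$ for the constants above.

Let $G$ be finite. Apply Theorem~\ref{known}(iii) with $x=2\Delta_0(3)$. The outer-torsos are contractions of $G$, so they have no $3$-fat Kuratowski minor. By Theorem~\ref{known}(iv) it suffices to show that they are uniformly quasi-planar. If an outer-torso has an isometric cycle of length at least $\Delta(3)$, this follows from Proposition~\ref{drawing} and Theorem~\ref{known}(i).

Otherwise its cycle space is generated by cycles of length at most $K'=\Delta(3)$, because isometric cycles generate the cycle space. Decompose it again, with $x=2\Delta_0(K')$. The new outer-torsos inherit this property of the cycle space. So Proposition~\ref{drawing} applies to them with $K'$ in place of $K$, and we conclude by Theorem~\ref{known}(i) and (iv).

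Now let $G$ be infinite and locally finite. Obtain a finite graph $G_i$ by contracting the components of $G-B(o,i)$, and let $H_i$ be a planar graph on $V(G_i)$ as in the theorem. Distances in $G_i$ between fixed vertices of $G$ are eventually those in $G$, and each vertex has only finitely many possible neighbours in the graphs $H_i$ for large $i$. So a subsequence of the $H_i$ converges to a graph $H$ on $V(G)$ satisfying the same inequalities. This graph is countable and all its finite subgraphs are planar, so it is planar.
\end{proof}

\section{Open problems}

The compactness argument above uses local finiteness, and we do not know how to avoid it. The difficulty is that a subgraph can have fat minors that the whole graph does not have.

\begin{question}
Does Theorem~\ref{main} hold for countable graphs with vertices of infinite degree?
\end{question}

Our proof excludes both Kuratowski graphs at once, through Lemma~\ref{planar}. By \cite{AJKW,ADG2}, the only complete graph for which the fat minor conjecture of \cite{GP} is undecided is $K_5$.

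\begin{question}
Is every graph with no $K$-fat $K_5$ minor quasi-isometric to a graph with no $K_5$ minor? Does the same hold for $K_{3,3}$?
\end{question}

\begin{question}
Let $\Sigma$ be a closed surface. If a finite graph has none of the excluded minors of $\Sigma$ as a $K$-fat minor, is it quasi-isometric to a graph embeddable in $\Sigma$, with constants depending only on $K$ and $\Sigma$?
\end{question}

\end{document}
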